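\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.9cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}
\title{The product-free measure of special linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
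We show that a product-free subset of $\SL_k(\ZZ_p)$ has measure $O(p^{-(k-2)/2})$, with an absolute implied constant. A new construction shows that this is the true order of magnitude for every even $k\ge4$; for odd $k$ it is correct within a factor $O(\sqrt p)$. The same results hold over finite fields. The case $k=4$ shows that the exponent $1/3$ in Gowers' theorem on quasi-random groups cannot be improved. We also improve the upper and the lower bound for the product-free measure of $\Sp_{2k}(\ZZ_p)$.
\end{abstract}
\maketitle

\section{Introduction}

How large can a subset $A$ of a group be if no product of two of its elements lies in $A$? Such sets are called product-free, and their study in arbitrary finite groups goes back to Babai and S\'os~\cite{BS}. Kedlaya~\cite{Ked1} showed that a group acting transitively on $N>1$ points has a product-free subset of density $\gg N^{-1/2}$. In the other direction, Gowers~\cite{Gow} proved that the density never exceeds $m^{-1/3}$, where $m$ is the least degree of a non-trivial representation. Nikolov and Pyber~\cite{NP} observed that $A^3$ is the whole group as soon as $A$ is denser than this.

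For the alternating and the special linear groups, $m$ and $N$ are comparable, so that there is a gap between the exponents $1/3$ and $1/2$. Kedlaya~\cite{Ked2} raised the question whether Gowers' bound can be sharpened. For the alternating groups the gap was closed up to logarithms by Eberhard~\cite{Eb}, and the extremal sets were found by Keevash, Lifshitz and Minzer~\cite{KLM}; there Kedlaya's construction is the right one. For $\SL_k(\FF_q)$, Evra, Kindler and Lifshitz~\cite{EvKL} showed that a large product-free set has increased density on a coset of a stabilizer of vectors and covectors. To our knowledge, however, the exponent $1/3$ has not been improved for these groups.

This paper is concerned with these groups and with their $p$-adic counterparts, which were studied by Bardestani and Mallahi-Karai~\cite{BM}. We keep their notation.

\begin{definition}
Let $G$ be a compact group with Haar probability measure $\mu$. The \emph{product-free measure} $\pf(G)$ is the supremum of $\mu(A)$ over measurable sets $A$ with $A^2\cap A=\emptyset$. We write $m(G)$ for the least degree of a non-trivial continuous complex representation of $G$.
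\end{definition}

Throughout, $R$ is either the field $\FF_q$ or the ring $\ZZ_p$, and in the second case we put $q=p$. The upper bounds of~\cite{BM,Gow} and the construction of~\cite{Ked1} give\footnote{In the arXiv version of~\cite{BM} the upper bound for $\SL_k(\ZZ_p)$ is printed as $(p^k-p^{k-1})^{-1/3}$. The degree estimate proved there yields $(p^{k-1}-p^{k-2})^{-1/3}$, which is what we use. By Theorem~\ref{sharp} the printed form fails for $k=4$ and large $p$.}
\begin{equation}\label{old}
q^{-(k-1)/2}\ll\pf(\SL_k(R))\ll q^{-(k-1)/3},\qquad
q^{-(2k-1)/2}\ll\pf(\Sp_{2k}(R))\ll q^{-k/3}.
\end{equation}
Our first result lowers the threshold above which a set must have a full triple product.

\begin{theorem}\label{cover}
There is an absolute constant $C$ with the following property. Let $A$ be a measurable subset of $G$, where either
\begin{enumerate}
\item[a)] $G=\SL_k(R)$, $k\ge3$, and $\mu(A)>Cq^{-(k-2)/2}$, or
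\item[b)] $G=\Sp_{2k}(R)$, $k\ge2$, $q$ is odd, and $\mu(A)>Cq^{-(2k-3)/3}$.
\end{enumerate}
Then $A^{\epsilon_1}A^{\epsilon_2}A^{\epsilon_3}=G$ for all $\epsilon_1,\epsilon_2,\epsilon_3\in\{1,-1\}$. In particular $A^3=G$.
\end{theorem}

A set is product-free exactly when $1\notin AAA^{-1}$. Together with a new construction, Theorem~\ref{cover} therefore gives our main result.

\begin{theorem}\label{main}
With the same constant $C$,
\begin{align*}
\tfrac1{32}\,q^{-\lfloor (k-1)/2\rfloor}&\le\pf(\SL_k(R))\le Cq^{-(k-2)/2},&&k\ge3,\\
\tfrac1{11}\,q^{-(k-1)}&\le\pf(\Sp_{2k}(R))\le Cq^{-(2k-3)/3},&&k\ge2,\ q\text{ odd}.
\end{align*}
\end{theorem}

\begin{corollary}
For even $k\ge4$ we have $\pf(\SL_k(\ZZ_p))\asymp p^{-(k-2)/2}$, uniformly in $k$ and $p$. For each fixed $p$ we have $\pf(\SL_k(\ZZ_p))\asymp_p p^{-k/2}$ for all $k\ge3$.
\end{corollary}

The upper bounds have better exponents than~\eqref{old} for $\SL_k$ with $k\ge5$ and for $\Sp_{2k}$ with $k\ge4$. The lower bounds gain a factor of order $\sqrt q$ for $\SL_k$ with $k$ even and for all $\Sp_{2k}$. Thus neither of the two earlier estimates gives the true order for $\SL_6,\SL_8,\dots$. For $k=4$ it is Gowers' estimate that is right, and this answers Kedlaya's question in the negative for general groups.

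\begin{theorem}\label{sharp}
Let $G$ be $\SL_4(R)$ or the simple group $\mathrm{PSL}_4(\FF_q)$. Then, as $q\to\infty$,
\[ \left(\tfrac14-o(1)\right)m(G)^{-1/3}\le\pf(G)\le m(G)^{-1/3}. \]
\end{theorem}

We do not remove the factor $\sqrt q$ between our bounds for odd $k$, nor do we determine the exponential rate for the symplectic groups. We obtain nothing new for $\SL_2$ and $\SL_3$.

Let us describe the proof of Theorem~\ref{cover}\,a) and its sources. Following an idea of Ellis and Green used in~\cite{Eb}, we isolate the permutation representation on vectors. As in~\cite{Eb,KLM}, we then need only a one-sided estimate, which is governed by the negative entries of a matrix. In $\SL_k$ there are two such matrices, one for vectors and one for covectors. Both can have a large negative part, and indeed the three-set theorem of~\cite{Eb} has no analogue here (Remark~\ref{three}). The main new step is to replace $A$ by a weight on $A$, chosen by an extremal principle, for which one of the two negative parts is small enough. This rests on a fourth moment inequality on the space of matrices. It belongs to the family of hypercontractive inequalities developed in~\cite{KMS,ElKL,EvKL}, and the idea of transferring such an inequality to $\SL_k$ is from~\cite{EvKL}. We need a version for two functions with a precise dependence on $q$, and we prove it directly.

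The paper is arranged as follows. Section~\ref{prel} fixes notation and reduces to finite groups. Section~\ref{reps} collects the facts we need on representations of small degree. The fourth moment inequality is proved in Section~\ref{rankone}, and Theorem~\ref{cover} in Section~\ref{upper}. Section~\ref{lower} contains the construction and completes the proofs of Theorems~\ref{main} and~\ref{sharp}.

\section{Preliminaries and notation}\label{prel}

Constants implied by $O$, $\ll$ and $\asymp$ are absolute unless a subscript says otherwise. We often use the inequality $\prod_{i\ge1}(1-q^{-i})>1/4$.

It is enough to prove Theorem~\ref{cover} over $\FF_q$ and over the rings $\ZZ/p^r\ZZ$, with $C$ independent of $r$. Indeed, if $R=\ZZ_p$, inner regularity lets us assume that $A$ is compact. The image of $A$ modulo $p^r$ has density at least $\mu(A)$. Hence the compact set $A^{\epsilon_1}A^{\epsilon_2}A^{\epsilon_3}$ surjects onto every congruence quotient, and so equals $G$.

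Now let $G$ be finite. We write $\EE_G$ for the average over $G$ and $\|\cdot\|_t$ for the norm of $L^t(G,\mu)$. A \emph{density} is a function $f\ge0$ with $\EE_Gf=1$. Put $\check f(g)=f(g^{-1})$ and $(f_1*f_2)(h)=\EE_{g\in G}f_1(hg^{-1})f_2(g)$. For a unitary representation $\rho$ of degree $d_\rho$, put $\rho(f)=\EE_{g\in G}f(g)\rho(g)$. Then $\|f\|_2^2=\sum_\rho d_\rho\|\rho(f)\|_\HS^2$, the sum being over the irreducible representations.

Let $f$ be a density and let $f_1,f_2,f_3\in\{f,\check f\}$. Fourier inversion gives
\begin{equation}\label{inv}
(f_1*f_2*f_3)(h)=1+\sum_{\rho\ne1}d_\rho\tr\big(\rho(f_1)\rho(f_2)\rho(f_3)\rho(h)^{-1}\big).
\end{equation}
Since $\rho(\check f)=\rho(f)^*$, the term of $\rho$ has modulus at most $d_\rho\|\rho(f)\|_\HS^3$, and
\begin{equation}\label{tail}
\sum_{d_\rho\ge D}d_\rho\|\rho(f)\|_\HS^3\le D^{-1/2}\|f\|_2^3 .
\end{equation}
To prove Theorem~\ref{cover} it suffices to find a density $f$ supported on $A$ for which~\eqref{inv} is always positive. The choice $f=1_A/\mu(A)$ works whenever $\mu(A)>m(G)^{-1/3}$, by~\eqref{tail}. This is the argument of~\cite{Gow,NP}; see also~\cite{BNP}.

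\section{Representations of small degree}\label{reps}

Let $V=\FF_q^k$ with $k\ge3$, and put $V_0=V\setminus\{0\}$, $Q=q^k$ and $N=(Q-1)/(q-1)$. Splitting $\CC[V_0]$ under the action of the scalars and separating the constants, we get a decomposition of $\SL_k(\FF_q)$-modules
\begin{equation}\label{weil}
\CC[V_0]=1\oplus\tau_1\oplus\dots\oplus\tau_{q-1},\qquad d_{\tau_1}=N-1,\quad d_{\tau_i}=N\ \ (i\ge2).
\end{equation}
There are $q$ summands and $q$ orbits on $V_0\times V_0$, so the summands are irreducible and pairwise inequivalent. The $\tau_i$ are the Weil representations of $\SL_k(\FF_q)$. The permutation representation on $V_0^*=V^*\setminus\{0\}$ has the same character, and hence the same decomposition.

For odd $q$, the group $\Sp_{2k}(\FF_q)$ has two oscillator representations $\omega$ of degree $q^k$. Each is the sum of two irreducible representations of degrees $(q^k\pm1)/2$, and these four are its Weil representations. We have $\omega\otimes\bar\omega\cong\CC[\FF_q^{2k}]$, and for $k\ge3$ the restriction of $\omega$ to $\Sp_{2k-2}(\FF_q)$ is a multiple of an oscillator representation; see~\cite{Howe,Ger}. We use the following consequence of~\cite[Theorems 3.1 and 5.2]{TZ}.

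\begin{theorem}[Tiep--Zalesskii]\label{TZ}
There is an absolute constant $c>0$ such that a non-trivial irreducible representation which is not a Weil representation has degree at least $cq^{2k-4}$ for $\SL_k(\FF_q)$, $k\ge5$, and at least $cq^{2k-1}$ for $\Sp_{2k}(\FF_q)$, $k\ge2$, $q$ odd.
\end{theorem}

The next lemma is the root function argument of~\cite{BM}, which is stated there for faithful representations. See~\cite{BKMS} for general Chevalley groups.

\begin{lemma}\label{level}
Let $r\ge2$. A representation of $\SL_k(\ZZ/p^r\ZZ)$, $k\ge3$, that does not factor through reduction modulo $p^{r-1}$ has degree at least $p^{2k-2}/2$. For $\Sp_{2k}(\ZZ/p^r\ZZ)$, $p$ odd, the degree is at least $p^{2k}/3$. Moreover, $m(\SL_k(R))\ge q^{k-1}-1$ for $k\ge3$.
\end{lemma}

\begin{proof}
For $\SL_k$ the kernel of the reduction is $\mathfrak{sl}_k(\FF_p)$, which is spanned by the conjugates of the matrix unit $E_{1k}$. So the representation is non-trivial on $I+p^{r-1}E_{1k}$. Its restriction to the group $L\cong(\ZZ/p^r\ZZ)^{k-1}$ generated by the $I+E_{ik}$, $i<k$, therefore contains a character of order $p^r$. All such characters are conjugate under $\SL_{k-1}$, and there are at least $p^{r(k-1)}/2$ of them. In the same way, a non-trivial representation of $\SL_k(\FF_q)$ contains all $q^{k-1}-1$ non-trivial characters of the corresponding subgroup $\FF_q^{k-1}$. This gives the last assertion, since continuous representations of $\SL_k(\ZZ_p)$ factor through congruence quotients.

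For $\Sp_{2k}$ the kernel is $\operatorname{Sym}^2(\FF_p^{2k})$. It is spanned by the squares of vectors, that is, by the conjugates of one long root vector. So the restriction to the group of matrices $\left(\begin{smallmatrix}I&\sigma\\0&I\end{smallmatrix}\right)$, $\sigma=\sigma^T$, contains a character $\exp(2\pi i\tr(S\sigma)/p^r)$ with $S$ symmetric and $S_{11}$ a unit. It then contains the character of $T^TST$ for every $T\in\GL_k$. Let $T$ have first row $(t,a_2,\dots,a_k)$ and agree with $I$ elsewhere. The first row of $T^TST$ has entries $t^2S_{11}$ and $t(a_jS_{11}+S_{1j})$, so it takes $\frac12(p^r-p^{r-1})p^{r(k-1)}\ge p^{2k}/3$ values.
\end{proof}

Thus Theorem~\ref{TZ} remains true over $\ZZ/p^r\ZZ$, with a smaller $c$, if the Weil representations are understood to be pulled back from $\FF_p$.

\section{Functions of rank one}\label{rankone}

In this section $\|\cdot\|$ is the $L^2$ norm for the uniform probability measure on $\End(V)$. Fix a non-trivial additive character $\psi$ of $\FF_q$. The characters of $\End(V)$ are indexed by $V\otimes V^*$, the tensor $x\otimes\varphi$ corresponding to $g\mapsto\psi(\varphi(gx))$. We write $[x]$ for the line spanned by a non-zero vector or covector $x$.

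\begin{definition}
Let $\cL$ be the space of real functions on $\End(V)$ whose Fourier transform is supported on tensors of rank one. For $X\in\cL$ let $\hat X(x,\varphi)$ be the coefficient at $x\otimes\varphi$. For $x\in V_0$, $y\in V$, $\varphi\in V_0^*$ and $\eta\in V^*$ put
\[ X_x(y)=\sum_{\varphi}\hat X(x,\varphi)\psi(\varphi(y)),\qquad X^\varphi(\eta)=\sum_x\hat X(x,\varphi)\psi(\eta(x)). \]
We call these the \emph{kernel} and the \emph{dual kernel} of $X$, and we set $b(X)=\max|X_x(y)|$ and $b^*(X)=\max|X^\varphi(\eta)|$.
\end{definition}

The two kernels are the conditional expectations of $X$ given $gx=y$ and given $\varphi\circ g=\eta$, so they are real. We have
\begin{gather}
X(g)=\sum_{[x]}X_x(gx)=\sum_{[\varphi]}X^\varphi(\varphi\circ g),\notag\\
\sum_{x\ne0,\,y}X_x(y)^2=\sum_{\varphi\ne0,\,\eta}X^\varphi(\eta)^2=(q-1)Q\|X\|^2.\label{pars}
\end{gather}
Conversely, a real function on $V_0\times V$ that is invariant under $(x,y)\mapsto(\lambda x,\lambda y)$ and has mean zero in $y$ is the kernel of a unique $X\in\cL$. The same holds for dual kernels.

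\begin{proposition}\label{four}
Let $X,Y\in\cL$ satisfy $\|X\|,\|Y\|\le1$, $b(X)\le s$ and $b^*(Y)\le t$. Then
\[ \|XY\|^2\le5q+3s^2+3t^2+2qst. \]
\end{proposition}

\begin{proof}
Split the Fourier expansion of $XY$ into its parts of rank $0$, $1$ and $2$. The part of rank $0$ is the mean of $XY$, whose square is at most $1$.

The tensor $x\otimes\varphi+x'\otimes\varphi'$ has rank at most one exactly when $[x]=[x']$ or $[\varphi]=[\varphi']$. So the part of rank $1$ is the non-constant part of
\[ \sum_{[x]}X_x(gx)Y_x(gx)+\sum_{[\varphi]}X^\varphi(\varphi\circ g)Y^\varphi(\varphi\circ g)-\sum_\ell X_{(\ell)}(g)Y_{(\ell)}(g). \]
Here $\ell$ runs over the lines spanned by tensors of rank one, and $X_{(\ell)}$ is the part of $X$ with frequencies in $\ell$. Within each of the three sums, the non-constant parts of the summands have disjoint Fourier supports. Also $\max|X_{(\ell)}|^2\le q\|X_{(\ell)}\|^2\le q$. Hence the three non-constant parts have squared norms at most $s^2$, $t^2$ and $q$. The part of rank $1$ therefore has squared norm at most $3(s^2+t^2+q)$.

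For a two-dimensional subspace $E\subseteq V$ and a line $[x]\subset E$, put
\[ Y_{E,x}(g)=\sum_{[x']\subset E,\ [x']\ne[x]}Y_{x'}(gx'),\qquad H_E(g)=\sum_{[x]\subset E}X_x(gx)Y_{E,x}(g). \]
The rank $2$ part of $XY$ is the sum of the rank $2$ parts of the $H_E$. These are mutually orthogonal, because a tensor of rank two in $E\otimes V^*$ determines $E$. By the Cauchy--Schwarz inequality, the squared norm of their sum is at most
\begin{equation}\label{ranktwo}
\sum_E\|H_E\|^2\le\frac{q+1}{(q-1)Q}\sum_{x\ne0,\,y}X_x(y)^2\sigma(x,y),\qquad
\sigma(x,y)=\sum_{E\ni x}\EE\big[Y_{E,x}^2\,\big|\,gx=y\big].
\end{equation}
If $E$ is spanned by $x$ and $z$, the lines of $E$ other than $[x]$ are the $[z+\lambda x]$ with $\lambda\in\FF_q$, and $gz$ is uniform and independent of $gx$. So
\[ \EE\big[Y_{E,x}^2\,\big|\,gx=y\big]=\sum_\varphi\Big|\sum_{\lambda}\hat Y(z+\lambda x,\varphi)\psi(\lambda\varphi(y))\Big|^2. \]
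Each $E$ arises from $q(q-1)$ vectors $z$. Summing the right side over all $z\in V$ and expanding the square, we obtain $\sigma(x,y)\le\frac1{q-1}\sum_{\lambda\in\FF_q}\Gamma(\lambda x,\lambda y)$, where
\[ \Gamma(x,y)=\sum_{z,\varphi}\hat Y(z+x,\varphi)\overline{\hat Y(z,\varphi)}\psi(\varphi(y))
=\frac1Q\sum_{\varphi\ne0,\,\eta}Y^\varphi(\eta)^2\psi(\varphi(y)-\eta(x)). \]
The last expression shows that $\Gamma(\lambda x,\lambda y)=\Gamma(x,y)$ for $\lambda\ne0$ and that $\Gamma(0,0)\le q-1$. Thus $\sigma\le1+\Gamma$. Parseval's identity on $V\times V$ and~\eqref{pars} give
\[ \sum_{x,y}|\Gamma(x,y)|^2=\sum_{\varphi\ne0,\,\eta}Y^\varphi(\eta)^4\le t^2(q-1)Q,\qquad\sum_{x\ne0,\,y}X_x(y)^4\le s^2(q-1)Q. \]
By the Cauchy--Schwarz inequality again,~\eqref{ranktwo} is at most $(q+1)(1+st)$. Adding the three contributions finishes the proof.
\end{proof}

The following uncertainty principle allows us to apply Proposition~\ref{four} with one factor arbitrary.

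\begin{lemma}\label{split}
Every $Z\in\cL$ with $\|Z\|\le1$ can be written as $Z'+Z''$, where $Z',Z''\in\cL$ have norm at most $1$, $b(Z')\le2\sqrt q$ and $b^*(Z'')\le\sqrt q$.
\end{lemma}

\begin{proof}
Write $Z_x(y)=z'(x,y)+z''(x,y)$, where $z''$ keeps the values of modulus greater than $\sqrt q$ and $z'$ keeps the others. Subtracting from $z'$ and $z''$ their means in $y$, we obtain the kernels of $Z'$ and $Z''$. The bounds on the norms and on $b(Z')$ are clear. Since $|\widehat{Z''}(x,\varphi)|\le Q^{-1}\sum_y|z''(x,y)|$, we get from~\eqref{pars}
\[ b^*(Z'')\le\frac1Q\sum_{x\ne0,\,y}|z''(x,y)|\le\frac1{Q\sqrt q}\sum_{x\ne0,\,y}Z_x(y)^2\le\sqrt q.\qedhere \]
\end{proof}

\begin{corollary}\label{min}
Let $k\ge5$ and $G=\SL_k(\FF_q)$. Suppose that $X,Y,Z\in\cL$ have norm at most $1$ and that $b(X),b^*(Y)\le q^{-1/2}$. Then, in $L^2(G)$,
\[ \big\|\min(|X|,|Y|)\,Z\big\|_2\le20\sqrt q. \]
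\end{corollary}

\begin{proof}
We have $\min(|X|,|Y|)|Z|\le|XZ''|+|Z'Y|$. Proposition~\ref{four} bounds both $\|XZ''\|^2$ and $\|Z'Y\|^2$ by $22q$. The function $(XZ'')^2$ is a sum of functions each depending only on the images of four vectors. Since $k\ge5$, its averages over $\SL_k(\FF_q)$ and $\GL_k(\FF_q)$ agree. It is non-negative, and $\GL_k(\FF_q)$ has density greater than $1/4$ in $\End(V)$. Hence $\|XZ''\|_2^2\le88q$, and likewise $\|Z'Y\|_2^2\le88q$.
\end{proof}

\section{Upper bounds for the product-free measure}\label{upper}

\subsection{The special linear groups}
Let $k\ge5$ and let $G$ be $\SL_k(\FF_q)$ or $\SL_k(\ZZ/p^r\ZZ)$. In the second case $G$ acts on $V$, and elements of $\cL$ are evaluated on $G$, through reduction modulo $p$. Corollary~\ref{min} holds in both cases. For real functions on $V_0\times V_0$, or on $V_0^*\times V_0^*$, we use the inner product
\[ \langle u,u'\rangle_\circ=\frac1{(q-1)(Q-1)}\sum_{x,y}u(x,y)u'(x,y) \]
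and its norm $\|\cdot\|_\circ$. For a density $f$ on $G$ put
\[ a_f(x,y)=(Q-1)\,\EE_G\big[f\,1_{gx=y}\big],\qquad a_f^*(\varphi,\eta)=(Q-1)\,\EE_G\big[f\,1_{\varphi\circ g=\eta}\big]. \]
These functions are non-negative, are invariant under scaling both arguments by the same scalar, and have average $1$ in each argument. Writing $t_+=\max(t,0)$, define
\[ w(f)=\|a_f-1\|_\circ^2,\qquad v(f)=\|(1-a_f)_+\|_\circ^2,\qquad v^*(f)=\|(1-a_f^*)_+\|_\circ^2, \]
and let $v_0(f)=\min(v(f),v^*(f))$.

Let $K_f$ be the matrix with $(y,x)$ entry $(a_f(x,y)-1)/(Q-1)$. By~\eqref{weil} it is unitarily equivalent to $0\oplus\tau_1(f)\oplus\dots\oplus\tau_{q-1}(f)$. The same is true of the matrix with $(\varphi,\eta)$ entry $(a_f^*(\varphi,\eta)-1)/(Q-1)$. Consequently
\begin{equation}\label{w}
v(f),\,v^*(f)\le w(f)=\|a_f^*-1\|_\circ^2=N\sum_i\|\tau_i(f)\|_\HS^2\le2\|f\|_2^2 .
\end{equation}

\begin{lemma}\label{oneside}
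For $f_1,f_2,f_3\in\{f,\check f\}$ and $h\in G$,
\[ (f_1*f_2*f_3)(h)\ge1-4N^{-1/2}w(f)\,v_0(f)^{1/2}-O\big(q^{2-k}\|f\|_2^3\big). \]
\end{lemma}

\begin{proof}
By Section~\ref{reps} and~\eqref{tail}, the representations other than the $\tau_i$ contribute $O(q^{2-k}\|f\|_2^3)$ to the sum in~\eqref{inv}. Giving $\tau_1$ the weight $N$ instead of $N-1$ changes the sum by at most $\|\tau_1(f)\|_\HS^3\le(N-1)^{-3/2}\|f\|_2^3$, which is absorbed in this error. The $\tau_i$ then contribute $N\tr(K_1K_2K_3)$. Here $K_1=K_{f_1}$, $K_2=K_{f_2}$, and $K_3$ is $K_{f_3}$ multiplied by the permutation matrix of $h^{-1}$.

Since $K_{\check f}=K_f^T$, each $K_j$ has the same entries as $K_f$, in a different order. Write $K_j=K_j^+-K_j^-$ for the decomposition into entrywise positive and negative parts. Then $N\|K_j^\pm\|_\HS^2\le w(f)$ and $N\|K_j^-\|_\HS^2=v(f)$. Of the eight terms in the expanded trace, only the four with an odd number of factors $K_j^-$ can be negative. Hence $N\tr(K_1K_2K_3)\ge-4N^{-1/2}w(f)v(f)^{1/2}$. Computing the same trace on $\CC[V_0^*]$ gives the same inequality with $v^*(f)$.
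\end{proof}

We now choose $f$. For non-empty $B\subseteq G$, let $\cK(B)$ be the compact convex set of densities $f\le4\mu(B)^{-1}1_B$. Note that $\|f\|_2^2\le4/\mu(B)$ for $f\in\cK(B)$. Put
\[ \nu(B)=\min_{f\in\cK(B)}v(f),\qquad\nu^*(B)=\min_{f\in\cK(B)}v^*(f). \]

\begin{lemma}\label{witness}
If $\nu=\nu(B)>0$, there is an $X\in\cL$ with $\|X\|\le1$ and $b(X)\le\nu^{-1/2}$ such that
\[ \mu\{g\in B:X(g)<\nu^{1/2}\}<\mu(B)/4. \]
The same holds with $\nu^*(B)$ and $b^*$ in place of $\nu(B)$ and $b$.
\end{lemma}

\begin{proof}
Let $f_0$ attain the minimum and put $u=(1-a_{f_0})_+$. Then $0\le u\le1$ and $\|u\|_\circ^2=\nu$. For $f\in\cK(B)$, the derivative of $v((1-\epsilon)f_0+\epsilon f)$ at $\epsilon=0$ is $-2\langle u,a_f-a_{f_0}\rangle_\circ$, and it must be non-negative. Therefore
\[ \langle u,1-a_f\rangle_\circ\ge\langle u,1-a_{f_0}\rangle_\circ=\nu . \]
Let $\bar u(x)$ be the average of $u(x,y)$ over $y\in V_0$. Define $U\in\cL$ by $U_x(0)=0$ and $U_x(y)=\bar u(x)-u(x,y)$ for $y\ne0$. Then $b(U)\le1$, and $\|U\|^2\le\nu$ by~\eqref{pars}. For every $f\in\cK(B)$,
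\[ \EE_G[fU]=\frac1{q-1}\sum_{x,y\in V_0}\frac{a_f(x,y)}{Q-1}\big(\bar u(x)-u(x,y)\big)=\langle u,1-a_f\rangle_\circ\ge\nu. \]
If $\{g\in B:U(g)<\nu\}$ had measure at least $\mu(B)/4$, its normalized indicator would lie in $\cK(B)$ and violate this inequality. So $X=\nu^{-1/2}U$ is as required. The second statement is proved in the same way, using $a_f^*$ and dual kernels.
\end{proof}

\begin{proposition}\label{select}
Every set $A\subseteq G$ of measure $\alpha>0$ supports a density $f$ with
\[ \|f\|_2^2\le8\alpha^{-4/3},\qquad w(f)\,v_0(f)^{1/2}\ll\sqrt q/\alpha . \]
\end{proposition}

\begin{proof}
Put $\kappa(B)=\max\{1,\ q^{-1}\min(\nu(B),\nu^*(B))\}$. By definition, $\cK(B)$ contains an $f$ with $v_0(f)\le q\kappa(B)$. Applying~\eqref{w} to $1_B/\mu(B)$ shows that $\kappa(B)\le1/\mu(B)$.

Among the non-empty subsets of $A$, choose $B$ to maximize $\mu(B)\kappa(B)^{1/4}$. Write $\beta=\mu(B)$ and $\kappa=\kappa(B)$. Comparison with $A$ itself gives
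\begin{equation}\label{beta}
\alpha\le\beta\kappa^{1/4}\le\beta^{3/4}.
\end{equation}
If $\kappa=1$, take $f\in\cK(B)$ with $v_0(f)\le q$. Then $\|f\|_2^2\le4/\alpha$ and $w(f)\le8/\alpha$, and we are done.

Suppose that $\kappa>1$, so that $\nu(B),\nu^*(B)\ge q\kappa$. Lemma~\ref{witness} provides $X,Y\in\cL$ of norm at most $1$ with $b(X),b^*(Y)\le q^{-1/2}$, and a set $B'\subseteq B$ of measure at least $\beta/2$ on which $X,Y\ge\sqrt{q\kappa}$. The maximality of $B$ forces $\kappa(B')\le16\kappa$. So there is an $f\in\cK(B')$ with $v_0(f)\le16q\kappa$. It satisfies $\|f\|_2^2\le8/\beta\le8\alpha^{-4/3}$.

We may assume that $w=w(f)>0$. Define $Z\in\cL$ by $Z_x(0)=0$ and $Z_x(y)=w^{-1/2}(a_f(x,y)-1)$ for $y\ne0$. Then $\|Z\|\le1$ and $\EE_G[fZ]=w^{-1/2}\langle a_f,a_f-1\rangle_\circ=w^{1/2}$. Since $f$ is supported on $B'$, Corollary~\ref{min} gives
\[ w^{1/2}\le\frac{\EE_G\big[f\min(|X|,|Y|)\,|Z|\big]}{\sqrt{q\kappa}}\le\frac{20\|f\|_2}{\sqrt\kappa}. \]
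Thus $w\le3200/(\beta\kappa)$. By~\eqref{beta}, $w\,v_0(f)^{1/2}\le12800\sqrt q/(\beta\kappa^{1/2})\le12800\sqrt q/\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cover} for $\SL_k$]
For $k=3,4$ we have $(k-1)/3\ge(k-2)/2$, so the claim follows from Lemma~\ref{level} and the end of Section~\ref{prel}. Let $k\ge5$, $\alpha=\mu(A)$ and $\delta=q^{-(k-2)/2}/\alpha$. Take $f$ from Proposition~\ref{select}. Since $N\ge q^{k-1}$, Lemma~\ref{oneside} gives
\[ (f_1*f_2*f_3)(h)\ge1-O(\delta)-O(\delta^2) \]
for every $h$. As $\delta<1/C$, this is positive when $C$ is large enough.
\end{proof}

\subsection{The symplectic groups}
Here the Weil representations are much smaller than all the others, but their matrix coefficients are too flat to correlate well with a set. The passage from a moment bound to such a statement by H\"older's inequality is standard; see for instance~\cite{EKLM}.

\begin{lemma}\label{flat}
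Let $q$ be odd and $k\ge3$. Let $\rho$ be a Weil representation of $\Sp_{2k}(\FF_q)$, and let $F(g)=\tr(T\rho(g))$ for a matrix $T$. Then $\|F\|_4^4\ll q\|F\|_2^4$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a non-trivial irreducible constituent of $\rho\otimes\bar\rho$. It occurs in the permutation representation on $\FF_q^{2k}\setminus\{0\}$, so it has a non-zero vector fixed by $\Sp_{2k-2}(\FF_q)$. Weil representations have no such vector, by the restriction rule in Section~\ref{reps}. Hence $d_\sigma\ge cq^{2k-1}$.

Next, decompose that permutation representation as $\bigoplus_\chi C_\chi$, according to the characters $\chi$ of the scalars. There are three orbits on pairs of lines: equal, distinct and orthogonal, and non-orthogonal. Each contributes at most one dimension to $\operatorname{Hom}(C_\chi,C_{\chi'})$, and it does so only if $\chi'=\chi$, $\chi'=\chi=1$ and $\chi'=\chi^{-1}$ respectively. So $C_\chi$ is multiplicity-free and shares constituents only with $C_{\chi^{-1}}$. Thus $\sigma$ has multiplicity at most $2$ in $\rho\otimes\bar\rho$.

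Now $|F(g)|^2=\tr\big((T\otimes\bar T)(\rho\otimes\bar\rho)(g)\big)$. Its $\sigma$-component is $\tr(T_\sigma\sigma(g))$, where $T_\sigma$ is a sum of at most two diagonal blocks of $T\otimes\bar T$ in a basis adapted to the decomposition. Schur orthogonality gives $\|T\|_\HS^2=d_\rho\|F\|_2^2$ and
\[ \|F\|_4^4=\|F\|_2^4+\sum_{\sigma\ne1}\frac{\|T_\sigma\|_\HS^2}{d_\sigma}\le\|F\|_2^4+\frac{2\|T\|_\HS^4}{cq^{2k-1}}\ll q\|F\|_2^4.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cover} for $\Sp_{2k}$]
By Section~\ref{reps} we have $m(G)\gg q^k$. This settles the case $k\le3$, in which $k/3\ge(2k-3)/3$. Let $k\ge4$, $\alpha=\mu(A)$, $f=1_A/\alpha$ and $\delta=q^{-(2k-3)/3}/\alpha$. For a Weil representation $\rho$, let $F(g)=d_\rho\tr(\rho(f)^*\rho(g))$. Then
\[ d_\rho\|\rho(f)\|_\HS^2=\|F\|_2^2=\EE_G[fF]\le\|f\|_{4/3}\|F\|_4\ll(q/\alpha)^{1/4}\|F\|_2 . \]
So the term of $\rho$ in~\eqref{inv} has modulus at most $d_\rho^{-1/2}\|F\|_2^3\ll q^{-k/2}(q/\alpha)^{3/4}=\delta^{3/4}$. There are four such terms. By~\eqref{tail}, the other non-trivial representations contribute $O(q^{-(2k-1)/2}\alpha^{-3/2})=O(\delta^{3/2})$. Hence~\eqref{inv} is positive when $C$ is large enough.
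\end{proof}

\section{Lower bounds}\label{lower}

Preimages of product-free sets under a surjective homomorphism are product-free, so we may work over $\FF_q$. Kedlaya's sets~\cite{Ked1} consist of elements that send a base point $e$ into a set $I$ and send $I$ off itself. We use the same mechanism with $I$ a cone with vertex $e$, which allows $I$ to be much larger.

The case $k=4$ shows the idea. Colour the points of $\mathbb P^1(\FF_q)$ red and blue, in nearly equal numbers. Let $A$ consist of the $g\in\SL_4(\FF_q)$ such that $g_{41}=0$, $[g_{21}:g_{31}]$ is a red point, and $[g_{43}:-g_{42}]$ is a blue point. For $a,b\in A$ we have $(ab)_{41}=a_{42}b_{21}+a_{43}b_{31}\ne0$, so $A$ is product-free.

\begin{lemma}\label{cone}
Let $G$ be a group of linear automorphisms of a finite vector space, let $W$ be a subspace, and let $0\ne e\in W$. Put
\[ \cG=\{g\in G:\ ge\in W,\ \ g^2e\notin W,\ \ \dim(W\cap g^{-1}W)\le2\}. \]
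Then $G$ has a product-free subset of measure at least $\mu(\cG)/4$ that is invariant under the scalar matrices in $G$.
\end{lemma}

\begin{proof}
For $g\in\cG$, let $P(g)$ be the span of $e$ and $ge$, and let $P'(g)=W\cap g^{-1}W$. The space $P'(g)$ contains $e$ but not $ge$. So $P(g)$ is a plane, different from $P'(g)$. Colour the planes of $W$ through $e$ red or blue, independently and with equal probabilities. Let $A$ be the set of $g\in\cG$ for which $P(g)$ is red and $P'(g)$ is either the line $[e]$ or a blue plane. Each $g\in\cG$ lies in $A$ with probability at least $1/4$, so some colouring gives $\mu(A)\ge\mu(\cG)/4$.

Suppose that $a,b,ab\in A$. Then $be\in W$ and $abe\in W$, so $P(b)\subseteq P'(a)$. These spaces are then the same plane, which is both red and blue, a contradiction. Finally, the conditions defining $A$ are unchanged when $g$ is multiplied by a scalar.
\end{proof}

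\begin{proof}[Proof of Theorem~\ref{main} for $\SL_k$]
The upper bound follows from Theorem~\ref{cover}. Let $s=\lfloor(k-1)/2\rfloor$ and let $W$ have codimension $s$. A uniformly random $g$ sends $e$ into $W\setminus[e]$ with probability
\[ \frac{q^{k-s}-q}{q^k-1}\ge q^{-s}(1-q^{-1}). \]
Condition on $ge=y\in W\setminus[e]$. Since $\dim W\ge s+1$, we can choose independent vectors $e,x_1,\dots,x_s$ in $W$ with $x_1=y$. As $s+1<k$, each $gx_i$ is uniform outside the span of the previous images. So $gx_1,\dots,gx_s$ are independent modulo $W$ with probability at least $\prod_{i=1}^s(1-q^{-i})$. When this happens, $g^2e=gx_1\notin W$, and the map $W\to V/W$ induced by $g$ is onto. Its kernel $W\cap g^{-1}W$ then has dimension $k-2s\le2$. Therefore
\begin{equation}\label{count}
\mu(\cG)\ge q^{-s}(1-q^{-1})\prod_{i=1}^s(1-q^{-i})\ge q^{-s}/8,
\end{equation}
and Lemma~\ref{cone} applies.
\end{proof}

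\begin{proof}[Proof of Theorem~\ref{sharp}]
For $k=4$, Lemma~\ref{cone} and~\eqref{count} give $\pf(G)\ge(1-q^{-1})^2/(4q)$. This includes $\mathrm{PSL}_4(\FF_q)$, because the set is invariant under scalars. By Lemma~\ref{level}, $m(G)\ge q^3-1$, and the lower bound follows. The upper bound is that of~\cite{Gow,BM}, recalled in Section~\ref{prel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} for $\Sp_{2k}$]
Again only the lower bound remains. Let $\Omega$ be the symplectic form, $L$ a totally isotropic subspace of dimension $k-1$, $W=L^\perp$ and $e\in W\setminus L$. Since $q\ge3$, the vector $y=ge$ lies in $W\setminus(L\cup[e])$ with probability
\[ \frac{q^{k+1}-q^{k-1}-(q-1)}{q^{2k}-1}\ge\tfrac79\,q^{1-k}. \]
Condition on such a value of $y$. By Witt's theorem, for $z\notin[e]$ the vector $gz$ is uniform among the $z'\notin[y]$ with $\Omega(y,z')=\Omega(e,z)$.

Take first $z=y$. The functional $\Omega(y,\cdot)$ is non-zero on $W$, so $g^2e\in W$ with probability at most $q^{1-k}\le1/3$. Next, a union bound over the lines of $L$ shows that $gL\cap L\ne0$ with probability at most
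\[ \frac{q^{k-1}-1}{q-1}\cdot\frac{q^{k-1}-1}{q^{2k-1}-q}\le\frac1{q(q-1)}\le\frac16 . \]
If $gL\cap L=0$, then $W\cap g^{-1}W=(L+g^{-1}L)^\perp$ has dimension $2$. Hence $\mu(\cG)\ge\frac7{18}q^{1-k}$, and Lemma~\ref{cone} gives $\pf(G)\ge\frac7{72}q^{1-k}\ge\frac1{11}q^{1-k}$.
\end{proof}

\begin{remark}\label{three}
It is essential in Theorem~\ref{cover}\,a) that the three factors come from a single set. Let $k=3s$, let $W\subset V$ have codimension $s$, let $W_1$ be a hyperplane of $W$, and fix $e\in V_0$. In $\SL_k(\FF_q)$ put
\[ A=\{g:W\cap g^{-1}W\subseteq W_1\},\qquad B=\{g:ge\in W\setminus W_1\}. \]
Then $AB\cap B=\emptyset$ and $\mu(B)\ge q^{-s}/2$. With probability at least $1/4$ the space $W\cap g^{-1}W$ has dimension $s$. It is then uniform among the subspaces of $W$ of that dimension, and so lies in $W_1$ with probability $1/(q^s+1)$. Thus $A$ and $B$ both have measure $\gg q^{-k/3}$, which is far above the threshold of Theorem~\ref{cover} when $k$ is large.
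\end{remark}

\end{document}
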